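\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\Prb}{\mathbb P}
\newcommand{\B}{\mathsf B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}

\title{LOCAL LLL in $\Ot(\log\log n)$ Rounds for Bounded Degree\\
and $\Ot(\log^3\log n)$ Rounds in General}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the constructive Lov\'asz Local Lemma on bounded-degree graphs in
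$\Ot(\log\log n)$ randomized and $\Ot(\log n)$ deterministic LOCAL rounds.
Both bounds are optimal up to lower-order factors, and the first establishes
the Chang--Pettie conjecture up to a $\poly(\log\log\log n)$ factor.
They hold under the classical criterion $ep(d+1)\le1$, and more generally
under Shearer's criterion with any constant slack. For arbitrary degrees and
$pd^{1000}<1$, we improve the $\poly(\log\log n)$ bound of Flin, Ghaffari,
Halld\'orsson, Maus and Nolin to $\Ot(\log^3\log n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

The round complexity of the Lov\'asz Local Lemma (LLL) governs a whole class
of distributed problems. Chang and Pettie~\cite{CP19} showed that, on
bounded-degree graphs, every locally checkable problem with a sublogarithmic
randomized algorithm reduces to an LLL with a polynomial criterion. They
conjectured that such an LLL can be solved in $O(\log\log n)$ rounds. The
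known lower bounds are $\Omega(\log\log n)$ for randomized
algorithms~\cite{BFH16} and $\Omega(\log n)$ for deterministic
ones~\cite{CKP19}.

Flin, Ghaffari, Halld\'orsson, Maus and Nolin~\cite{FGHMN26} recently gave a
$\poly(\log\log n)$-round algorithm for all degrees, under the criterion
$pd^{1000}<1$. Two gaps remained, even for bounded degree. The first is in the
running time. The network decomposition of~\cite{GG24} leads to
$\Ot(\log^2\log n)$ randomized and $\Ot(\log^2n)$ deterministic rounds, the
squares of the lower bounds. The second is in the criterion. Under
$ep(d+1)\le1$, the best randomized bound we know of is
$O(\log n)$~\cite{CPS17}.

We close both gaps for bounded degree, up to lower-order factors, and we
narrow the first for all degrees. Throughout, $\Ot(f)$ means
$f\cdot\poly(\log f)$.

\paragraph{The LOCAL model.}
The vertices of a graph exchange messages of unbounded size with their
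neighbors in synchronous rounds, and local computation is free~\cite{Lin92}.
They know an upper bound $n$ on their number and have distinct identifiers of
$O(\log n)$ bits. By enlarging $n$ polynomially, we assume that it is
sufficiently large and that the identifiers lie in $[n]$. An event holds
\emph{w.h.p.}\ if it fails with probability at most $n^{-\gamma}$, where the
constant $\gamma$ can be prescribed.

\paragraph{The LLL problem.}
Each vertex $v$ of a graph $G$ holds a bad event $A_v$, determined by a set
$V_v$ of independent variables with finite ranges. Events that share a
variable are adjacent. The degree of $G$ is at most $d\ge2$, and
$\Prb[A_v]\le p$. Communicating on $G$, the vertices must output consistent
values for their variables so that no $A_v$ occurs.

An instance satisfies \emph{Shearer's criterion with slack $\eps$} if
\[
 \sum_{I\subseteq U\text{ independent}}\ \prod_{v\in I}
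 \bigl(-(1+\eps)\Prb[A_v]\bigr)>0\qquad\text{for all }U\subseteq V(G).
\]
With $\eps=0$, this is the exact condition under which the graph and the
probabilities guarantee that abstract events can be avoided~\cite{She85}.
The classical criterion $ep(d+1)\le1$ implies it with
$1+\eps=e(d/(d+1))^d>1$.

\begin{theorem}\label{thm:bounded}
Fix $d\ge2$ and $\eps>0$. Every $n$-event variable LLL of dependency degree at
most $d$ that satisfies Shearer's criterion with slack $\eps$ can be solved
\begin{enumerate}
\item[(a)] deterministically in $\log n\cdot\poly(\log\log n)$ rounds, and
\item[(b)] w.h.p.\ in $\log\log n\cdot\poly(\log\log\log n)$ rounds.
\end{enumerate}
In particular, for fixed $d$ both bounds hold whenever $ep(d+1)\le1$.
\end{theorem}

\begin{theorem}\label{thm:general}
Every $n$-event variable LLL with $pd^{1000}<1$ can be solved w.h.p.\ in
$\Ot(\log^3\log n)$ rounds, uniformly in $d\ge2$.
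\end{theorem}

For comparison with Theorem~\ref{thm:general}, the recursion
in~\cite{FGHMN26} multiplies the cost of its subroutines by up to
$(\log\log n)^{\log_223}$, and $\log_223>4.5$. That paper announces
improvements to its constants without stating them.

We do not remove the last $\poly(\log\log\log n)$ factor, so the exact
Chang--Pettie conjecture remains open. We also do not extend
Theorem~\ref{thm:bounded} to unbounded degree.

Section~\ref{sec:prelim} collects known tools, Section~\ref{sec:proof} proves
both theorems, and Section~\ref{sec:context} discusses earlier work and
consequences.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph notations.}
We write $\B_G(U,r)$ for the vertices within distance $r$ of $U$, and omit the
subscript for the dependency graph. The power $G^r$ joins vertices at distance
at most $r$. We use $|\B(v,r)|\le d^{r+1}$, and the fact that an $n$-vertex
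graph of degree at most $D$ has at most $n(eD)^t$ connected sets of size $t$.
Logarithms are binary. A \emph{network decomposition} is a partition into
low-diameter clusters, colored so that adjacent clusters have different colors.

\paragraph{LLL notations.}
For a partial assignment $y$, the \emph{marginal} $\Prb_y[A]$ is the
probability of $A$ when the unassigned variables are sampled independently.
The \emph{residual instance} consists of the events that have an unassigned
variable, viewed as events over those variables. If every marginal is below
$1$, then solving the residual instance solves the original one.
As in~\cite{GHK18,FGHMN26}, $\ret(x,U)$ is the assignment $x$ with the
variables in $\bigcup_{u\in U}V_u$ erased.

Call an instance \emph{light} if $\sum_{u\in\B(v,1)}\Prb[A_u]\le1/8$ for all
$v$. With weights $2\Prb[A_v]$, a light instance satisfies the asymmetric LLL
criterion with slack $1/2$. It therefore satisfies Shearer's criterion with
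that slack~\cite{KS11}.

\begin{lemma}[Deterministic tools;
\cite{GG24,GHK18,CPS17,MT10}]\label{lem:tools}
On graphs with identifiers in $[N]$, one can deterministically
\begin{enumerate}
\item[(a)] compute a network decomposition with $O(\log N)$ colors and
diameter $O(\log N)$, and a maximal independent set (MIS), in
$\Ot(\log^2N)$ rounds;
\item[(b)] solve an LLL with $epd^2\le1/2$ in $\Ot(\log^3N)$ rounds;
\item[(c)] solve a light LLL in $\poly(\log N)$ rounds.
\end{enumerate}
\end{lemma}
Part (a) is due to Ghaffari and Grunau~\cite{GG24}. Combined
with~\cite{GHK18}, it derandomizes any algorithm for a locally checkable
problem at the cost of a factor $\Ot(\log^2N)$. Applying this to the
algorithms of~\cite{CPS17} and~\cite{MT10} gives (b) and (c).

\begin{lemma}[Short identifiers; cf.\ \cite{Lin92,CKP19}]\label{lem:ids}
There is a constant $c_0$ with the following property. Consider a class of
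instances closed under induced subinstances. Suppose a deterministic algorithm
solves those with identifiers in $[N]$ in $T\ge1$ rounds, and its output can be
checked in $T$ rounds. Then any $n$-vertex instance in the class whose
$(4T+2)$-balls have at most $\sqrt{N/c_0}$ vertices can be solved
deterministically in $O(T\log^*n)$ rounds.
\end{lemma}

\paragraph{Witness DAGs.}
We follow Haeupler and Harris~\cite{HH17}. A \emph{witness DAG} is an acyclic
digraph with nodes labeled by events, in which two nodes are joined exactly
when their labels are equal or adjacent. Its \emph{weight} is the product, over
its nodes, of the probabilities of their labels.

A \emph{resampling table} holds independent samples, in rows $0,1,\dots$, of
each variable. A node reads a variable from row $j$ if exactly $j$ of its
in-neighbors use that variable. The DAG is \emph{compatible} with the table if
every node's event occurs on the values it reads. The probability of this is
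the weight of the DAG.

Run the Moser--Tardos algorithm from the table, and direct an edge from each
resampling to every later resampling of the same or an adjacent event. A
resampling and its ancestors then form a compatible witness DAG with a single
sink.

\begin{lemma}[Witness DAGs through a vertex; a corollary
of~\cite{Vie86,KS11,HH17}]\label{lem:dags}
Assume Shearer's criterion with slack $\eps\in(0,1]$. For every vertex $u$, the
single-sink witness DAGs that have between $s$ and $s'$ nodes and contain the
label $A_u$ have total weight at most $3\eps^{-1}s'(1+\eps/2)^{-s}$.
\end{lemma}

Lemmas~\ref{lem:ids} and~\ref{lem:dags} are proved in Appendix~\ref{app}.

\section{Proof}\label{sec:proof}

\subsection{Proof outline}

We first treat bounded degree under a polynomial criterion
(Lemma~\ref{lem:poly}). We derandomize shattering by conditional expectations.
The potential has one term for each \emph{witness}, a set of $\Theta(\log n)$
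events that must not all become dangerous. It is enough to consider witnesses
of diameter $\poly(\log\log n)$. Two vertices can fix their variables
simultaneously unless they affect the same term. Since we can afford to drop
half of the events from each term, $\Ot(\log n)$ time slots suffice.

Assigning the time slots is itself a derandomization problem, but an easier
one. Random slots would work even if an adversary picked each vertex's slot
from a short random list. Lemma~\ref{lem:select} solves problems with this
kind of slack deterministically. Every vertex acts as a referee for a large
ball and approves most entries of most lists there. Each vertex then takes an
entry approved by most nearby referees.

Next we shatter instances that satisfy only Shearer's criterion
(Lemma~\ref{lem:shatter}). We assign variables in a constant number of sparse
phases, and resample so that the remaining instance is light after each phase.
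Where resampling goes on for too long, we keep the state from before the phase.
This gives a sublogarithmic algorithm, which the Chang--Pettie argument turns
into a reduction to the polynomial criterion.

For arbitrary degrees, we stop the exponent amplification of~\cite{FGHMN26}
once the exponent is $\poly(\log\log n)$. Lemma~\ref{lem:large} replaces all
the remaining levels by a procedure whose radius grows additively.

\subsection{Selecting labels with referees}

Fix a finite alphabet $\Sigma$. A \emph{pattern} $\pi$ maps a nonempty vertex
set $\dom\pi$ to $\Sigma$. A family $\cP$ of patterns is
\emph{$\theta$-sparse} if
\[
 \sum_{\pi\in\cP}(\theta/|\Sigma|)^{|\dom\pi|}<1.
\]
A labeling is \emph{$\cP$-free on $U$} if it extends no $\pi\in\cP$ with
$\dom\pi\subseteq U$.

\begin{lemma}[Label selection]\label{lem:select}
For every $\beta\in(0,1)$ there is a constant $C$ such that the following
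holds. Let $H=G^g$ have degree at most $D$, where $D\ge\log n$ and
$g,D,\Sigma$ are common knowledge. Let $\cP$ be a $(C\log D)$-sparse family
whose domains are cliques of $H$. Suppose a fixed rule determines $\cP$ from
$G$ and its identifiers, and each vertex can list the patterns containing it
in $O(g)$ rounds.

Then $O(g\log n)$ deterministic rounds suffice to compute a labeling
$x:V(G)\to\Sigma$ with this property: every clique $T$ of $H$ has a subset $U$
with $|T\setminus U|\le\beta|T|+\log n$ on which $x$ is $\cP$-free.
\end{lemma}

\begin{proof}
Put $\eta=\beta/72$ and $R=\lceil\log n\rceil$. Each vertex $c$ is the referee
for $W_c=\B_H(c,R)$. Parts I and II describe computations internal to a
referee. Part III gives the algorithm.

\subsubsection*{Part I --- Filtering lists}
Let $\mathcal Q$ be a $\theta$-sparse family over an alphabet $\Lambda$, with
$\theta=m/\eta$. The \emph{$\mathcal Q$-filter} takes an ordered vertex set $U$
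and a list in $\Lambda^m$ for each vertex of $U$. It maintains
\[
 \Phi=\sum_{\pi\in\mathcal Q}\ \prod_{u\in\dom\pi}a_u(\pi(u)),
\]
where initially every function $a_u$, also for $u\notin U$, is the constant
$\theta/|\Lambda|$. To process the next vertex $v$, put
\[
 f(\sigma)=\sum_{\pi:\,\pi(v)=\sigma}\ \prod_{u\in\dom\pi\setminus\{v\}}a_u(\pi(u)),
\]
and let $\bar f$ be the mean of $f$ over $\Lambda$. A letter $\sigma$ is
\emph{banned} if $f(\sigma)>\bar f/\eta$. The entries of $v$'s list that are
not banned are \emph{approved}, and $a_v$ becomes the indicator of the
approved letters.

The terms containing $v$ summed to $\theta\bar f$ before this step, and they
sum to at most $m\bar f/\eta=\theta\bar f$ after it. Hence $\Phi<1$
throughout, and no pattern consists entirely of approved entries.

Call $v$ \emph{unlucky} if more than $2\eta m$ of its entries are banned. At
most an $\eta$ fraction of $\Lambda$ is banned at $v$, and this set depends
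only on earlier lists. Suppose the lists are independent and uniform. By a
Chernoff bound, $v$ is unlucky with conditional probability at most
$e^{-\eta m/3}$. For a fixed order, it follows that
\begin{equation}\label{eq:unlucky}
 \Prb[\text{more than $\eta|U|$ vertices are unlucky}]
 \le\bigl(2e^{-\eta^2m/3}\bigr)^{|U|}.
\end{equation}

\subsubsection*{Part II --- Three levels of lists}
Let $\Sigma_0=\Sigma$ and $\Sigma_{i+1}=\Sigma_i^{m_i}$ for $i=0,1,2$, so that
a letter of $\Sigma_{i+1}$ is a list over $\Sigma_i$. Put $\theta_i=m_i/\eta$.
Choose $m_2=O(n^2)$, then $m_1=O(\log n)$, and then $m_0=O(\log D)$ such that
\begin{equation}\label{eq:sizes}
 n^22^{n^2}e^{-\eta m_2/3}<1,\qquad
 2n\theta_2e^{-\eta^2m_1/3}\le\tfrac14,\qquad
 2eD(D+1)\theta_1e^{-\eta^2m_0/3}\le\tfrac14.
\end{equation}
Take $C$ with $\theta_0\le C\log D$. Referee $c$ defines three families,
where $\cP_i$ is over $\Sigma_i$.
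\begin{itemize}
\item $\cP_0$ consists of the patterns of $\cP$ with domain in $W_c$.
\item $\cP_1$ consists of the maps $U\to\Sigma_1$ for which some order of $U$
makes more than $\eta|U|$ vertices unlucky in the $\cP_0$-filter. Here $U$
ranges over the $H$-connected subsets of $W_c$ of size at least $\log n$.
\item $\cP_2$ is defined in the same way from the $\cP_1$-filter, except that
$U$ ranges over all nonempty subsets of $W_c$.
\end{itemize}

Each $\cP_i$ is $\theta_i$-sparse. For $i=0$ this is the hypothesis. For
$i=1$, note that the decision of the $\cP_0$-filter at $v$ depends only on its
earlier decisions at $H$-neighbors of $v$, because domains are cliques. So the
filter treats the components of $H[U]$ separately, and the order matters only
through the acyclic orientation it induces on $H[U]$. Such an orientation is
determined by its in-degrees, so there are at most $(D+1)^{|U|}$ of them.
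By~\eqref{eq:unlucky} and~\eqref{eq:sizes}, the sum defining sparseness is at
most $\sum_{t\ge\log n}n4^{-t}<1$. For $i=2$, there are at most $n^t$ ordered
sets of size $t$, so the sum is at most $\sum_{t\ge1}4^{-t}<1$.

There are at most $n2^{n^2}$ pairs $(G,c)$ with identifiers in $[n]$. By the
first inequality in~\eqref{eq:sizes}, we can fix a letter $x^3_v\in\Sigma_3$
for each identifier $v$ so that the following holds for all admissible pairs:
the $\cP_2$-filter, run on $W_c$ in identifier order, finds no unlucky vertex.
These letters are part of the algorithm.

In a run of the $\cP_0$-filter, call $v$ \emph{early} if its $H$-component
within the prefix ending at $v$ has fewer than $\log n$ vertices. Every clique
contains fewer than $\log n$ early vertices. In the other two filters, no
vertex is early.

\begin{claim}\label{clm:orders}
Let $i\in\{0,1\}$, and let a labeling by $\Sigma_{i+1}$ be $\cP_{i+1}$-free on
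$U\subseteq W_c$. There is a distribution on orders of $U$ under which each
vertex is unlucky and not early in the $\cP_i$-filter with probability at most
$\eta$.
\end{claim}
\begin{proof}
Call such a vertex \emph{lost}. In any order, at most an $\eta$ fraction of
every prefix is lost. For $i=1$, this holds because the labeled prefix is not
in $\cP_2$. For $i=0$, lost vertices lie in components of the prefix of size at
least $\log n$, and no such labeled component is in $\cP_1$.

Given a probability distribution $w$ on $U$, order $U$ by decreasing $w$. Then
$w$ is a nonnegative combination of indicators of prefixes, so the lost
vertices have total $w$-mass at most $\eta$. The minimax theorem now gives the
claim.
\end{proof}

\subsubsection*{Part III --- Combining the referees' advice}
Let $\phi_v$ be the distribution on $\B_H(v,R)$ with $\phi_v(c)$ proportional
to $2^{-\dist_H(v,c)}$. For $i=2,1,0$, each vertex $v$ chooses an entry
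$x^i_v$ of its list $x^{i+1}_v$. Each referee $c$ maintains a distribution on
sets $U^i_c\subseteq W_c$ on which $x^i$ is $\cP_i$-free, starting from
$U^3_c=W_c$. These distributions are computed explicitly and are never sampled.

In step $i$, referee $c$ considers the $\cP_i$-filter on $U^{i+1}_c$ with the
lists $x^{i+1}$. It uses the identifier order if $i=2$, and the random order
from Claim~\ref{clm:orders} otherwise. For each $v\in W_c$ and $j\in[m_i]$, it
sends $v$ the number
\[
 b_c(v,j)=\Prb\bigl[v\notin U^{i+1}_c,\text{ or $v$ is not early and its $j$th entry is banned}\bigr].
\]
The mean of $b_c(v,j)$ over $j$ is at most $\Prb[v\notin U^{i+1}_c]+3\eta$.
Vertex $v$ chooses the entry $j$ minimizing $\sum_c\phi_v(c)b_c(v,j)$ and
reports it to its referees. The set $U^i_c$ consists of the vertices of
$U^{i+1}_c$ whose chosen entry was approved. By Part I, $x^i$ is $\cP_i$-free
on this set.

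Each step takes $O(gR)$ rounds, and the output is $x=x^0$. Let $E_c$ be the
random set of early vertices in the last step. Summing over the three steps
gives
\begin{equation}\label{eq:approval}
 \sum_c\phi_v(c)\,\Prb[v\notin U^0_c\cup E_c]\le9\eta\qquad\text{for every }v.
\end{equation}

Now fix a clique $T$ and a vertex $u\in T$. Let $\nu(c)=2^{-\dist_H(u,c)}/Z$ on
$\B_H(u,R-1)$, where $Z\ge1$ normalizes $\nu$. For $v\in T$, the normalizer of
$\phi_v$ is at most $2(Z+n2^{-R})\le4Z$, and hence $\nu\le8\phi_v$.
Draw $c$ from $\nu$. By~\eqref{eq:approval}, the expected size of
$T\setminus(U^0_c\cup E_c)$ is at most $72\eta|T|=\beta|T|$. Take an outcome
meeting this bound and put $U=T\cap U^0_c$. Since $|T\cap E_c|<\log n$, this
set is as required.
\end{proof}

\subsection{Deterministic LLL under a polynomial criterion}

\begin{lemma}\label{lem:poly}
For fixed $d\ge2$, every LLL with $pd^{1000}<1$ can be solved
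deterministically in $\log n\cdot\poly(\log\log n)$ rounds.
\end{lemma}

\begin{proof}
Give each variable an owner among the events that use it. Then $A_u$ depends
only on variables owned by vertices of $\B(u,1)$. Put $s=\lceil8\log n\rceil$
and $N=\lceil c_0(sd^5)^2\rceil$. Let $T=\poly(\log\log n)$ be the time in
Lemma~\ref{lem:tools}(c) for this $N$, and put $r=8T+8$.

A \emph{witness} is a set of $s$ vertices that is connected in $G^7$ and whose
pairwise distances lie between $3$ and $r$. There are at most
$n(ed^8)^s\le(2ed^8)^s$ witnesses.

\subsubsection*{Part I --- Assigning time slots}
We apply Lemma~\ref{lem:select} with $H=G^{r+2}$, $\beta=1/(8(d+1))$ and
$\Sigma=[K]$. The required sparseness is $\theta=O(r+\log\log n)$. Let
$h=\lceil s/16\rceil$. A pattern consists of $h$ disjoint pairs in $\B(S,1)$,
for some witness $S$, with equal labels within each pair. Each $\B(S,1)$ is a
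clique of $H$. The sum defining sparseness is at most
\[
 (2ed^8)^s\,\frac{((d+1)s)^{2h}}{h!}\,K^h\Bigl(\frac\theta K\Bigr)^{2h}
 \le(2ed^8)^{16h}\Bigl(\frac{16e(d+1)^2s\theta^2}{K}\Bigr)^h.
\]
This is below $1$ for a suitable $K=O(s\theta^2)$.

Regard the resulting labels as time slots, and fix a witness $S$. Deleting at
most $\beta(d+1)s+\log n\le s/4$ vertices from $\B(S,1)$ leaves a set with no
pattern. A maximal family of disjoint equal-slot pairs in that set covers at
most $2(h-1)\le s/8$ vertices, which we also delete. The remaining vertices
have distinct slots. Since the balls $\B(u,1)$ for $u\in S$ are disjoint, we
obtain a set $S^*\subseteq S$ such that
\begin{equation}\tag{$\star$}\label{eq:slots}
 |S^*|\ge s/2\quad\text{and the vertices of $\B(S^*,1)$ have distinct slots.}
\end{equation}
Choose each $S^*$ canonically. Finally, split the slots according to a proper
coloring of $G^2$ with $O(1)$ colors, computed in $O(\log^*n)$ rounds. This
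preserves~\eqref{eq:slots}, and now no event depends on two vertices in the
same slot.

\subsubsection*{Part II --- Fixing variables}
Let $y$ be the current partial assignment, initially empty. Call $u$
\emph{dangerous} if $\Prb_y[A_u]>q:=d^{-100}$. Let $b=(d+2)/(d+1)$, and let
$w(u)$ count the vertices of $\B(u,1)$ whose slot is still to come. Define
\[
 \Psi=\sum_{\text{witnesses }S}\ \prod_{u\in S^*}\frac{b^{w(u)}\,\Prb_y[A_u]}{q}.
\]
Initially $\Psi\le(2ed^8)^s(ep/q)^{s/2}<1$.

We go through the slots in order. In its slot, $v$ does nothing if $\B(v,1)$
contains a dangerous vertex. Otherwise it assigns its variables so that
\begin{enumerate}
\item[(i)] the sum of the terms with $v\in\B(S^*,1)$ does not increase, and
\item[(ii)] no marginal grows by more than a factor $(d+1)(d+2)$.
\end{enumerate}
Such values exist. In each term in (i), exactly one factor involves $v$, and
by~\eqref{eq:slots} no other vertex in this slot affects the term. Random
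values therefore divide the sum by $b$ in expectation. By Markov's inequality,
(i) fails with probability less than $1/b$, and (ii) with probability less
than $1/(d+2)$. These two bounds add up to $1$.

Thus $\Psi$ never increases, and at the end no witness consists entirely of
dangerous vertices. Each slot takes $O(r)$ rounds.

\subsubsection*{Part III --- Solving the residual instance}
Once an event is dangerous, its marginal never changes. So all marginals are at
most $(d+1)(d+2)q$, and the residual instance is light. Also, every residual
event is within distance $2$ of a dangerous vertex.

Let $B$ be a $(4T+2)$-ball of the residual instance, and let $\cD$ be the set
of dangerous vertices within $G$-distance $2$ of $B$. Then $\cD$ is connected
in $G^5$, and its pairwise distances are at most $r$. Start a set $S$ with one
vertex of $\cD$. As long as some vertex of $\cD$ is at distance at least $3$
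from $S$, there is one at distance between $3$ and $7$, and we add it. This
stops before $|S|=s$, since $S$ would otherwise be a witness. Hence
$B\subseteq\B(S,4)$ and $|B|\le sd^5$.

Lemmas~\ref{lem:tools}(c) and~\ref{lem:ids} now solve the residual instance in
$O(T\log^*n)$ rounds. The total time is
$O(r\log n+rK)=\log n\cdot\poly(\log\log n)$.
\end{proof}

\subsection{Shattering up to Shearer's bound}

\begin{lemma}\label{lem:shatter}
Fix $d$ and $\eps>0$, and let $\Pi$ be an LLL of degree at most $d$ that
satisfies Shearer's criterion with slack $\eps$. In $O(\log^*n)$ randomized
rounds we can construct a light LLL of bounded degree whose components have
size $\poly(\log n)$ w.h.p. It can be simulated on $G$ with constant overhead,
and any solution of it yields a solution of $\Pi$ in $O(\log^*n)$ rounds.
\end{lemma}

\begin{proof}
Assume $\eps\le1$. All colorings below use $O(1)$ colors and take
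$O(\log^*n)$ rounds~\cite{Lin92}.

\subsubsection*{Part I --- An instance with small loads}
Let $s$ be a large constant and $k=(d+1)^2s$. Give each variable an owner, and
let $Y_v$ consist of the first $(d+1)s$ rows of the resampling table for the
variables owned by $v$. We define an instance $\Pi'$ on the variables $Y_v$. For
each single-sink witness DAG with between $s$ and $(d+1)s$ nodes, it has the
bad event that this DAG is compatible.

The \emph{support} of this event is the closed neighborhood of the DAG's
labels. It is a connected set of at most $k$ vertices, and their variables
determine the event. Each vertex lies in the supports of $O(1)$ events. The
\emph{load} of a vertex is the sum of the marginals of these events. By
Lemma~\ref{lem:dags}, for large $s$ all initial loads are at most
\[
 \mu:=3\eps^{-1}k(1+\eps/2)^{-s}\le10^{-4}k^{-4}.
\]

A solution of $\Pi'$ yields a solution of $\Pi$ as follows. Run Moser--Tardos
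from the table, in sweeps through the classes of a proper coloring of $G$. The
DAG of a resampling consists of its sink and the DAGs of at most $d+1$ earlier
resamplings. So the first DAG with at least $s$ nodes would have at most
$(d+1)s$ nodes, which is excluded. A resampling in sweep $t\ge2$ has an
in-neighbor in sweep $t-1$ or $t$, so by induction its DAG has at least $t$
nodes. Hence sweep $s$ resamples nothing, and we have a solution.

Let $\Gamma$ join two vertices if they lie in a common support. It has bounded
degree, and for the rest of this proof distances are measured in $\Gamma$.
We will find a partial assignment for $\Pi'$ with all loads at most $1/(8k)$,
whose unassigned vertices induce components of size $\poly(\log n)$ in
$\Gamma$ w.h.p. Its residual instance is light and proves the lemma.

\subsubsection*{Part II --- Resampling with meters}
Each vertex $z$ draws independent copies $Y_z^0,Y_z^1,\dots$ of $Y_z$. It also
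draws independent \emph{thresholds} $\xi_z^0,\xi_z^1,\dots$, uniform in
$(0,1/(16k))$. It keeps an \emph{index} $j(z)$ and a \emph{meter}, both
initially $0$. The current partial assignment gives $z$ the value
$Y_z^{j(z)}$ if $z$ has been \emph{opened}, and no value otherwise.

To \emph{test} an event, add its current marginal to the meter of every vertex
in its support, and mark the event as not \emph{pending}. If the meter of some
such $z$ now exceeds $\xi_z^{j(z)}$, the event \emph{fires}. Every vertex in its
support then increments its index and resets its meter to $0$. Every event
whose support meets this support becomes pending, including the event that
fired.

We use constants $L$ and $M$, chosen in Part III. Color the vertices with
$\chi$ colors so that vertices of equal color are at distance more than $2L$.
Note that $\chi$ does not depend on $M$. Also color the events so that events
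of equal color have disjoint supports. A \emph{sweep} goes through the event
colors and tests the pending events of each. Phase $i=1,\dots,\chi$ has three
steps.
\begin{enumerate}
\item Open the vertices of color $i$. Every event whose support contains such
a vertex becomes pending.
\item Perform $M$ sweeps.
\item \emph{Drop} the events that are still pending, that is, mark them as not
pending.
\end{enumerate}
Let $x_i$ be the partial assignment after phase $i$.

We keep only some of the changes made by this process. Consider the vertices
that have color $i$ or lie in the support of a firing of phase $i$. The
\emph{islands} of phase $i$ are the components that these vertices induce in
$\Gamma^2$. Each firing of the phase belongs to one island. An island is
\emph{large} if it has at least $M$ firings. It is \emph{rejected} if it is
large or lies within distance $2$ of a rejected island of an earlier phase.
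Otherwise it is \emph{accepted}.

Let $y_0$ be empty. Let $y_i$ agree with $x_i$ on the accepted islands of phase
$i$, and with $y_{i-1}$ elsewhere. Rejections do not affect the process $x_i$
itself. Our output is $y_\chi$. An island that is not large has bounded size,
so $y_\chi$ can be computed in $O(1)$ rounds given the colorings.

Let $Z_i$ be the union of the islands rejected up to phase $i$. By induction,
$y_i=x_i$ outside $Z_i$. In particular, every vertex left unassigned by
$y_\chi$ lies in $Z_\chi$.

\begin{claim}
Under each $y_i$, every load is at most $1/(8k)$.
\end{claim}
\begin{proof}
We use induction on $i$. The load of $z$ depends only on $\B_\Gamma(z,1)$, so
it is unchanged unless this ball meets an accepted island of phase $i$. If it
does, then the ball is disjoint from $Z_i$, and so $y_i=x_i$ on it.

A dropped event was made pending by a firing in the last sweep of its phase.
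An event firing in sweep $t\ge2$ was made pending by a firing in sweep $t-1$ or
$t$. Following this chain back shows that the support of a dropped event meets
a large island. Hence no event at $z$ has been dropped so far.

Consider an event at $z$. If it has never been pending, it has its initial
probability. Otherwise it was tested, without firing, after the last opening
or change of index in its support. Its current marginal is then included in
the current meter of $z$. So the load is at most $\mu+1/(16k)\le1/(8k)$.
\end{proof}

\subsubsection*{Part III --- The rejected islands form small components}
Join two firings, from any phases, if their supports intersect. A \emph{cell}
is the union of the supports in one component of this graph. A vertex in the
support of no firing is a cell by itself. The cells partition the vertices. A
cell with $j\ge1$ firings has at most $kj$ vertices and diameter at most $j$.
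Two cells, or two islands, are \emph{adjacent} if they are within distance $2$.
Let $J$ bound the degree of $\Gamma^2$.

\begin{claim}\label{clm:cells}
There is an integer constant $C$, independent of $L$ and $M$, such that
w.h.p.\ every connected family of $m$ cells has at most $C(m+\log n)$ firings.
\end{claim}
\begin{proof}
Record the firings in a family of cells as a witness DAG, where events are
adjacent if their supports intersect. We first show that a fixed DAG with node
labels $F_1,\dots,F_j$ arises in this way with probability at most
\begin{equation}\label{eq:record}
 \prod_{i=1}^j16k^2(k+1)\Prb[F_i].
\end{equation}
A cell includes all firings at its vertices, so the DAG determines the indices
at each of its firings. For each node, guess the number of open vertices in its
support and a vertex whose threshold was exceeded. There are at most $k(k+1)$
guesses per node. An event is tested at most once with given indices and a
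given number of open vertices. So each guess designates one test and one
threshold, and distinct nodes designate distinct thresholds.

Condition on all values and all other thresholds. If the guesses are right,
the run equals the run in which each designated threshold is declared to be
exceeded at its designated test and not before. The latter run does not depend
on the designated thresholds. Each of them must therefore lie in a fixed
interval, whose length is the marginal of $F_i$ at the designated test. These
marginals depend on disjoint sets of copies $Y_z^{j'}$ and have means
$\Prb[F_i]$. This proves~\eqref{eq:record}.

Next we sum~\eqref{eq:record} over the connected DAGs with $j\ge1$ nodes whose
cell contains a given vertex $z$. The \emph{height} of a node is the length of
the longest path ending at it. Labels and heights determine the DAG. Join each
node of positive height to an in-neighbor one level lower, and extend this
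forest to a spanning tree. Root the tree at a node whose support contains $z$.
Mark each tree edge as an upward forest edge, a downward forest edge, or an
extra edge. The marks determine the heights.

There are at most $4^j3^j$ marked plane trees. The support of each child meets
that of its parent, so the possible labels of a node have total probability at
most $k\mu$. The sum is therefore at most
$(12\cdot16k^3(k+1)\mu)^j\le16^{-j}$.

Finally, explore a connected family of $m$ cells with $j$ firings
breadth-first. For each cell in turn, list the $\Gamma^2$-edges at its
vertices. The whole list has length at most $J(kj+m)$. Specify a starting
vertex, the number of firings in each cell, and the $m-1$ list positions that
lead to new cells. The firing counts have at most $2^{j+m}$ possibilities. The
positions have at most
\[
 (2Jk)^m\Bigl(1+\frac1{2Jk}\Bigr)^{J(kj+m)}\le(2Jk)^me^{(j+m)/2}
\]
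possibilities. Given these data, the earlier cells determine a vertex of the
next cell. Summing over one cell at a time, such a family exists with
probability at most $n(8Jk)^m4^{-j}$. Now sum over $m\ge1$ and
$j>C(m+\log n)$.
\end{proof}

Set $L=4C$, and assume the conclusion of Claim~\ref{clm:cells}.

\begin{claim}\label{clm:islands}
There is a constant $C'$, independent of $M$, such that every connected family
of $t$ islands, from any phases, has at most $C'(t+\log n)$ vertices and
firings.
\end{claim}
\begin{proof}
Call a cell \emph{long} if it has at least $L$ firings, and \emph{short}
otherwise. Every firing of phase $i$ is linked to a vertex of color $i$ by a
chain of intersecting firings. So every cell meeting an island of phase $i$
contains a vertex of color $i$. Since such vertices are more than $2L$ apart,
no two short cells meeting the same island are adjacent. The cells meeting an
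island form a connected family. Hence each short one is adjacent to a long one,
unless it is the only cell of the island.

Suppose $a$ long cells meet the $t$ islands, and they have $f$ firings in
total. Select these cells. For each edge of a spanning tree of the islands,
also select two equal or adjacent cells, one meeting each of its two islands.
Then, while some unselected cell is adjacent to long cells in different
components of the selection, select it. This happens at most $a$ times if we
use only cells that meet the islands.

Now the long cells of each island lie in one component of the selection, and
so the selection is connected. It has at most $2a+2t$ cells. Thus
$f\le C(2a+2t+\log n)$. Since $a\le f/(4C)$, we get $f\le2C(2t+\log n)$.
The long cells have at most $kf$ vertices. At most $t+Jkf$ short cells meet the
islands, and each has at most $kL$ vertices and $L$ firings.
\end{proof}

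Choose $M>C'(2\chi+1)$, and put $h=\lceil\log n\rceil$. Consider a component of
the adjacency graph on rejected islands. Each of its members is within
$\chi-1$ steps of a large member. If it had $h$ large members, then some
connected family of at most $2\chi h$ islands would have at least $Mh$ firings,
contrary to Claim~\ref{clm:islands}.

By the same claim, every island has $O(\log n)$ vertices. Each vertex lies in
at most $\chi$ islands, so the adjacency graph has degree $O(\log n)$. The
component thus has at most $h\cdot O(\log n)^\chi$ islands. It follows that the
components of $\Gamma[Z_\chi]$ have size $\poly(\log n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}

\begin{proof}
(a) Lemmas~\ref{lem:shatter}, \ref{lem:tools}(c) and~\ref{lem:ids} give a
randomized algorithm for our instances. With identifiers in $[N]$, it runs for
$T=\poly(\log\log N)$ rounds and fails with probability at most $1/N$. Fix a
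constant $N>c_0d^{1000(2T+3)}$. In $O(\log^*n)$ rounds, color $G^{4T+2}$ with
$N$ colors, and use the colors as identifiers.

Following~\cite{CP19}, define an LLL whose variables are the random inputs of
this algorithm.\footnote{A vertex uses boundedly many copies and thresholds.
Each threshold is compared with finitely many locally computable numbers, so
these variables can be given finite ranges.} The bad event at $v$ is that its
output makes $A_v$ occur or disagrees with a neighbor's output. The subinstance
on $\B(v,2T+1)$ satisfies Shearer's criterion with slack $\eps$ and has
distinct identifiers in $[N]$. So this event has probability at most $1/N$.
It depends only on the random inputs in $\B(v,T+1)$, so $G^{2T+2}$ is a
dependency graph, of degree at most $d^{2T+3}$.

Lemma~\ref{lem:poly} therefore finds good random inputs deterministically in
$\log n\cdot\poly(\log\log n)$ rounds. Running the algorithm on them takes
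$T=O(1)$ more rounds.

(b) Apply Lemma~\ref{lem:shatter}. The resulting instance has bounded degree
and satisfies Shearer's criterion with slack $1/2$. W.h.p.\ its components have
size $\poly(\log n)$. Use part (a) in Lemma~\ref{lem:ids} with
$N=\poly(\log n)$. This takes
$\Ot(\log N)\cdot\log^*n=\log\log n\cdot\poly(\log\log\log n)$ rounds.
\end{proof}

\subsection{Arbitrary degrees with a large exponent}

From now on $d$ is arbitrary, and $\ell=\lceil\log\log n\rceil$.

\begin{lemma}\label{lem:large}
An LLL with $p\le d^{-\lambda}$ and $\lambda\ge\ell^5$ can be solved w.h.p.\ in
$\Ot(\ell^3)$ rounds.
\end{lemma}

\begin{proof}
In any graph, one can compute w.h.p.\ in $O(\ell)$ rounds an independent set
that is within distance $\rho_0=O(\ell)$ of every vertex~\cite{GV07,SEW13}.
Put
\[
 h=\lceil\log n\rceil,\quad J=\lceil\log h\rceil,\quad
 \rho_j=\rho_0+2j,\quad R=\rho_J,\quad q=d^{-\lambda/2},\quad t_j=(J-j)\kappa,
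\]
where $\kappa$ is a sufficiently large constant multiple of $\ell^2$. In this
proof, a \emph{ball} has radius at most $R$.

\subsubsection*{Part I --- Dangerous vertices and centers}
Sample a full assignment $X$. For a vertex set $W$, call $v$
\emph{$(W,t)$-dangerous} if $\Prb_{\ret(X,W\cup W')}[A_v]>q$ for some union
$W'$ of at most $t$ balls. Only balls meeting $\B(v,1)$ matter, and there are
$d^{O(R)}$ of them. Fix $W$. Since $Rt_0=O(\ell^4)$, Markov's inequality and a
union bound show that $v$ is $(W,t_0)$-dangerous with probability at most
$d^{O(Rt_0)}p/q\le d^{-\lambda/4}$. This event depends only on $V_v$, so these
events are independent over any independent set of vertices.

Apply the algorithm above to the subgraph induced by the
$(\varnothing,t_0)$-dangerous vertices. Call its output $S_0$ the set of
\emph{centers}, and let $H=G^{2R+2}[S_0]$. The following hold w.h.p.
\begin{enumerate}
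\item[(i)] Every component of $H$ has fewer than $h$ vertices.
\item[(ii)] For every vertex $c$ and every union $W$ of at most $h$ balls,
$\B(c,R+1)$ contains no independent set of $h$ vertices that are
$(W,t_0)$-dangerous.
\end{enumerate}
Indeed, each statement follows from a union bound over $nd^{O(Rh)}$
configurations, each of probability at most $d^{-\lambda h/4}$. In (ii), we
count only balls centered within distance $2R+2$ of $c$, since the others have
no effect.

By (i) and Lemmas~\ref{lem:tools}(a) and~\ref{lem:ids}, we can compute a
network decomposition of $H$ with $\chi=O(\ell)$ colors and diameter
$O(\ell)$. This takes $R\cdot\Ot(\ell^2)=\Ot(\ell^3)$ rounds on $G$. The centers
within distance $R+1$ of any vertex form a clique of $H$. They therefore meet
at most one cluster of each color.

\subsubsection*{Part II --- Growing the retracted set}
We construct sets $S_0\supseteq S_1\supseteq\dots\supseteq S_J$, keeping at
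most half of the remaining centers of each component at every step. Put
$W_{-1}=\varnothing$ and $W_j=W_{j-1}\cup\B(S_j,\rho_j)$. Let $\cD_j$ be the set
of $(W_{j-1},t_j)$-dangerous vertices. We maintain
\begin{equation}\label{eq:cover}
 \cD_j\subseteq\B(S_j,\rho_j),
\end{equation}
which holds for $j=0$ by the choice of $S_0$.

Let $v\in\cD_{j+1}$. Then $v\notin W_j$, because an event with all its variables
erased has marginal at most $p\le q$. By~\eqref{eq:cover}, $v\notin\cD_j$.
Hence the set $T_v=S_j\cap\B(v,\rho_j+1)$ has more than $\kappa$ members.
Otherwise we could add their balls to the $t_{j+1}$ balls that make $v$
dangerous, and conclude that $v\in\cD_j$.

Each $c\in S_j$ chooses a maximal independent subset of
$\cD_{j+1}\cap\B(c,\rho_j+1)$ as its \emph{representatives}. The part of $W_j$
relevant to these vertices is a union of fewer than $h$ balls, by (i). So $c$
has fewer than $h$ representatives by (ii), and each component has fewer than
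$h^2$. For each representative $v$, some cluster contains at least
$\kappa/\chi$ members of $T_v$. Assign $v$ to such a cluster.

Each cluster now finds a subset of at most half of its members in $S_j$ that
meets $T_v$ for all its assigned representatives $v$. To see that one exists,
keep each member with probability $1/4$. The size bound holds with probability
at least $1/2$, and some $T_v$ is missed with probability at most
$h^2e^{-\kappa/(4\chi)}<1/2$. Let $S_{j+1}$ be the union of these subsets.
Every vertex of $\cD_{j+1}$ is within distance $1$ of a representative, and so
within distance $\rho_j+2$ of $S_{j+1}$. This proves~\eqref{eq:cover} for $j+1$.

Each step takes $O(\ell R)$ rounds, so all $J$ steps take $O(\ell^3)$. At the
end $S_J$ is empty, and hence so is $\cD_J$. Every marginal under
$\ret(X,W_{J-1})$ is therefore at most $q$.

\subsubsection*{Part III --- Assigning the erased variables}
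We finish as in~\cite{FG17}. Give each erased variable to a center within
distance $R$ of an event that uses it. The erased variables of any event then
belong to at most one cluster of each color.

For $i=1,\dots,\chi$, each cluster of color $i$ assigns its variables so that
all affected marginals are at most $q(e(d+1))^i$. Under random values, each
marginal exceeds this bound with probability at most $1/(e(d+1))$, by Markov's
inequality. These failures have dependency degree at most $d$, so suitable
values exist by the LLL. Since $q(e(d+1))^\chi<1$, the final assignment is a
solution. This part takes $O(\chi\ell R)=O(\ell^3)$ rounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

\begin{proof}
We use the amplification in~\cite[Lemma 3.1]{FGHMN26}. Let $d$ be at least an
absolute constant $d_{\min}$, and let $p\le d^{-\lambda}$ with
$1000\le\lambda\le\log n$. In $O(1)$ rounds, that lemma constructs an LLL on
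$G^{23}$ with degree bound $d^{23}$ and exponent $\lambda^2/700$. Any solution
of the new instance can be converted w.h.p.\ into a solution of the old one.

By its proof and Appendix A of that paper, the conversion consists of
$O(\ell)$ rounds of other work and the following two tasks, where
$k=\lfloor\lambda/16\rfloor$.
\begin{itemize}
\item $O(\ell)$ MIS computations on graphs of degree less than $k^2$.
\item One LLL of degree at most $k$, with probabilities at most $(ek)^{-3}$ and
components of size $\poly(\log n)$.
\end{itemize}
For each MIS, $O(\log k)$ rounds of Ghaffari's algorithm leave components of
size $\poly(\log n)$ w.h.p.~\cite{Gha16,GHMN26}. By
Lemmas~\ref{lem:tools}(a) and~\ref{lem:ids}, these take $\Ot(\ell^2)$ more
rounds. The LLL takes $\Ot(\ell^3)$ rounds by Lemmas~\ref{lem:tools}(b)
and~\ref{lem:ids}. So one conversion takes $\Ot(\ell^3)$ rounds.

If $d<d_{\min}$, apply Theorem~\ref{thm:bounded}. Otherwise amplify
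repeatedly, starting from $\lambda=1000$. After $i$ steps the exponent is
$700(10/7)^{2^i}$, so it reaches $\ell^5$ for some $i\le\log\log\ell+O(1)$.
Solve that instance by Lemma~\ref{lem:large}, and perform the $i$ conversions
in reverse order. One round on any of these instances costs at most
$23^i=\poly(\log\ell)$ rounds on $G$. The total time is $\Ot(\ell^3)$, and a
union bound over the $i+1$ stages gives success w.h.p.
\end{proof}

\section{Further Context, Related Work, and Applications}\label{sec:context}

\subsection{Earlier bounds}

\paragraph{Sharp criteria.}
The LLL is due to Erd\H{o}s and Lov\'asz~\cite{EL75}, and
Shearer~\cite{She85} determined its threshold. Kolipaka and
Szegedy~\cite{KS11} showed that the Moser--Tardos algorithm~\cite{MT10} works
up to that threshold, and Haeupler and Harris~\cite{HH17} sharpened the
parallel analysis. The distributed resampling algorithms
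of~\cite{MT10,CPS17} have logarithmic or larger round bounds on bounded-degree
graphs.

\paragraph{Polynomial criteria.}
Fischer and Ghaffari~\cite{FG17} gave the first sublogarithmic algorithm for
bounded degree. With the decomposition of Rozho\v{n} and
Ghaffari~\cite{RG20}, it takes $\poly(\log\log n)$ rounds. The corrected
analysis in~\cite{GHMN26} needs a criterion exponent above $8$, and gives
$O(d^2)+\Ot(\log^3\log n)$ rounds for exponents above $9$. For bounded degree,
derandomizing this algorithm by~\cite{GG24} and shattering again gives the
quadratic bounds quoted in the introduction. The standard use of a network
decomposition, one color at a time, cannot do substantially better~\cite{GG24}.
The Chang--Pettie conjecture is known for tree-structured dependency
graphs~\cite{CHLPU20}.

\subsection{Relation to previous techniques}

\paragraph{Referees and time slots.}
Averaging the solutions of many local subproblems is the approach of Kuhn,
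Moscibroda and Wattenhofer~\cite{KMW16} to linear programs. Exponentially
decaying weights are familiar from low-diameter
decompositions~\cite{LS93,MPX13}. Attaching fixed lists to identifiers goes
back to Linial~\cite{Lin92}, and the union bound over all networks is as
in~\cite{CKP19}. The filter is a conditional-expectation argument, close to
prediction with specialists~\cite{FSSW97}. Lemma~\ref{lem:select} combines
these ideas so that the referees never have to agree on a clustering. The
freezing rule in Lemma~\ref{lem:poly} comes from~\cite{Beck91,MR98,FG17}.

\paragraph{Meters and rejected islands.}
Excluding all witnesses in a bounded range of sizes is the basis of the
deterministic algorithms in~\cite{MT10,CGH13}. It gives small loads, but the
dependency degree remains too large for the usual shattering argument. The
meters enforce a bound on the loads while charging each resampling to the
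probability of a single event. The islands let us undo a long repair without
breaking that bound.

\paragraph{Retractions.}
The dangerous vertices in Lemma~\ref{lem:large} extend those
of~\cite{FGHMN26}, which build on~\cite{CPS17,GHK18}. We let the allowed number
of extra balls decrease from step to step, so that every newly dangerous
vertex is close to many centers. Thinning centers while their radii grow
additively is the scheme of the Baswana--Sen spanner~\cite{BS07}.

\subsection{Further Corollaries}

A locally checkable labeling problem (LCL) has bounded degree, finitely many
labels, and solutions that can be checked in $O(1)$ rounds.

\begin{corollary}
Every LCL with randomized complexity $o(\log n)$ has randomized complexity
$\Ot(\log\log n)$ and deterministic complexity $\Ot(\log n)$.
\end{corollary}
\begin{proof}
The reduction of~\cite{CP19} turns the problem into a bounded-degree LLL with
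any desired polynomial criterion. It is deterministic and has constant
overhead. Apply Theorem~\ref{thm:bounded}.
\end{proof}

\begin{corollary}
Fix $k$. The bounds of Theorem~\ref{thm:bounded} hold for satisfying a CNF
formula whose clauses each have $k$ distinct variables and meet at most
$2^k/e-1$ other clauses. They also hold for $2$-coloring a $k$-uniform
hypergraph whose edges each meet at most $2^{k-1}/e-1$ other edges.
\end{corollary}
\begin{proof}
Under uniformly random values, both instances satisfy $ep(d+1)\le1$.
\end{proof}

\appendix
\section{Proofs of the Preliminary Lemmas}\label{app}

\subsection{Short identifiers}
\begin{proof}[Proof of Lemma~\ref{lem:ids}]
Linial's algorithm colors a graph of degree $D\ge1$ with $c_0D^2$ colors in
$O(\log^*n)$ rounds. Applied to $G^{4T+2}$, it uses at most $N$ colors and takes
$O(T\log^*n)$ rounds. Run the given algorithm with these colors as identifiers.

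For each $v$, the subinstance on $\B(v,2T+1)$ belongs to the class and has
distinct identifiers in $[N]$. The algorithm is therefore correct on it. The
vertices of $\B(v,T)$ have the same views there as in the whole instance, so
the check at $v$ succeeds.
\end{proof}

\subsection{Witness DAGs through a vertex}
\begin{proof}[Proof of Lemma~\ref{lem:dags}]
Let $Q(z)=\sum_{I\text{ independent}}\prod_{v\in I}(-z_v)$. Single-sink witness
DAGs are the pyramids of Viennot's theory of heaps. Those with sink label $A_u$
have the formal generating function $-z_u\,\partial_{z_u}\log Q(z)$, where
$z_v$ marks the label $A_v$~\cite{Vie86,KS11}.

Let $c_\alpha$ be the coefficient of $z^\alpha$ in $-\log Q$. Exactly
$\alpha_uc_\alpha$ single-sink DAGs have label multiplicities $\alpha$ and sink
label $A_u$. Summing over the sink label, $|\alpha|c_\alpha$ have
multiplicities $\alpha$. All of them have the same weight. If $\alpha_u\ge1$
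and $|\alpha|\le s'$, the second count is at most $s'$ times the first.

It remains to bound the DAGs with sink label $A_u$. For $0\le\rho<\eps$,
Haeupler and Harris~\cite[Section 2]{HH17} show that these DAGs $\tau$ satisfy
\[
 \sum_\tau\operatorname{weight}(\tau)\,(1+\rho)^{|\tau|}\le\frac{1+\rho}{\eps-\rho}.
\]
With $\rho=\eps/2$, those with at least $s$ nodes have total weight at most
$3\eps^{-1}(1+\eps/2)^{-s}$. Multiplying by $s'$ proves the lemma.
\end{proof}

\end{document}
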